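# The size of $k$-systems of curves on a surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $S$ be an orientable surface of genus $g$ with $n$ punctures and negative Euler characteristic, and let $\xi=3g-3+n\ge1$. We prove that the largest family of simple closed curves on $S$ that pairwise intersect at most $k$ times has size $\big(\Theta(1+k/\xi)\big)^{\xi}$, with universal constants. For fixed $S$, the clique number of the $k$-curve graph therefore has order exactly $k^{3g-3+n}$. The best previous upper bound was exponential in $\sqrt k$. We also determine, up to universal constants, the least number of crossings among $N\ge2\xi$ distinct simple closed curves, and we bound intersections of links in the $k$-curve graph by a polynomial of optimal degree.

## 1. Introduction

Throughout, $S$ is a connected orientable surface of genus $g$ with $n$ punctures, Euler characteristic $\chi<0$ and complexity $\xi=3g-3+n\ge1$. Boundary components may be treated as punctures. We have
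$$3|\chi|=2\xi+n,\qquad \tfrac23\xi\le|\chi|\le2\xi .$$
A *curve* is an isotopy class of essential, non-peripheral simple closed curves, and $i(\cdot,\cdot)$ is the geometric intersection number. A *$k$-system* is a set of curves with pairwise intersection numbers at most $k$. Let $N_S(k)$ be the largest size of a $k$-system, that is, the clique number of the $k$-curve graph.

The letters $c,C$ denote positive **universal** constants, which may change from line to line. We write $a\asymp b$ for $cb\le a\le Cb$.

### Previous results

Juvan, Malnič and Mohar [JMM] proved that $N_S(k)$ is finite. For fixed $S$, Aougab [Ao] proved $N_S(k)\le\exp(O_S(k))$. The best general bound we know of for large $k$ is due to Hubard and Parlier [HP, Corollary 1.3]:
$$N_S(k)\le(|\chi|+1)\exp\big(6\sqrt{2k|\chi|}+6\big).\tag{1}$$
It also applies to non-simple curves. The torus, to which the two cases with $\xi=1$ reduce, was solved exactly by Balla, Filakovský, Kielak, Kráľ and Schlomberg [B+], following work of Agol and of Aougab and Gaster.

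In the opposite regime, where $k$ is fixed and $|\chi|\to\infty$, Greene [Gr] proved $N_S(k)=O_k(|\chi|^{k+1}\log|\chi|)$, improving [Pr, ABG]. Aougab and Gaster [AG] proved quadratic growth for $k=1$.

### New results

**Theorem 1.** *For every $S$ and every $k\ge0$,*
$$\Big(1+\Big\lfloor\frac{k}{4\xi}\Big\rfloor\Big)^{\xi}\ \le\ N_S(k)\ \le\ C^{\xi}\Big(1+\frac k\xi\Big)^{\xi}.$$
*Thus $N_S(k)^{1/\xi}\asymp1+k/\xi$. In particular, $N_S(k)=\Theta_S(k^{3g-3+n})$ as $k\to\infty$.*

This improves (1) as soon as $k/\xi$ exceeds a universal constant. When $k$ is much smaller than $\xi$, the earlier bounds are better. The exponential bound of [Ao] is described there as essentially sharp, but the examples cited require the genus to grow with $k$.

The upper bound needs only control of the average intersection number. For a finite set $\Gamma$ of curves, let $\operatorname{cr}(\Gamma)$ be the sum of $i(\gamma,\gamma')$ over unordered pairs in $\Gamma$. Let $\operatorname{cr}_S(N)$ be its minimum over sets of size $N$.

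**Theorem 2.** *For every $S$,*
$$\operatorname{cr}_S(N)\asymp\begin{cases}\dfrac{N^2}{\xi}\log^2\dfrac N\xi,&2\xi\le N\le2^\xi,\\[2mm] \xi\,N^{2+1/\xi},&N\ge2^\xi.\end{cases}$$

The main new assertion is the lower bound in the second range. For a fixed closed surface, Jörg [J] proved the upper bound $O_g(N^{2+1/(3g-3)})$, while the best lower bound had order $N^2\log^2N$ [HP]. In the first range the lower bound comes from [HP], and Baader, Jörg and Parlier [BJP] proved it sharp for closed surfaces when $N$ is a fixed power of $g$.

**Theorem 3.** *Let $G\subset S$ be a finite graph whose complementary regions are discs or once-punctured discs. At most $C^\xi(1+L/\xi)^{2\xi}$ curves have an embedded representative that avoids the vertices of $G$ and meets its edges transversely at most $L$ times. If $S$ is closed, the representative need not be embedded.*

*In particular, if $\alpha$ and $\beta$ fill $S$, then*
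$$\#\{\gamma:\ i(\gamma,\alpha)\le k,\ i(\gamma,\beta)\le k\}\le C^\xi(1+k/\xi)^{2\xi}.$$

This replaces the quasi-polynomial bound of [Ao] on intersections of links. The exponent $2\xi$ is optimal for every pair $\alpha,\beta$. Indeed, on a fixed hyperbolic surface, $i(\gamma,\alpha)+i(\gamma,\beta)$ is at most a constant times the length of $\gamma$, and the number of curves of length at most $L$ has order $L^{2\xi}$ [Mir].

### Method

Trace functions of distinct curves are linearly independent. So curves can be counted by bounding the dimension of a space of polynomials on a representation variety. This gives the exact exponent, and Bézout's inequality controls the dependence on $S$ (§2).

In §3 we deduce a count of short curves, uniform over all Riemann surfaces, for a conformal metric that gives each thin collar a definite area. In this metric, crossing a collar of modulus $q^2$ costs $q$ and winding around it costs $1/q$, and these factors cancel in the count. Such weights appear in Minsky's extremal length estimates [Min]; see also [ABEM] for counting by extremal length in fixed genus.

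In §4 a length–area argument finds a Riemann surface on which half of a given family is short. This is a variant of the circle packing argument of Aougab and Souto [AS], also used in [ABG, HP]. Section 5 gives the construction and completes the proofs.

## 2. Counting curves by trace functions

Let $\Sigma$ be the compact surface with interior $S$, and write $\mathrm{SL}_2=\mathrm{SL}_2(\mathbb C)$. We use four known facts.

**(F1)** [CM, Theorem 1.1] Let $\delta$ range over isotopy classes of multicurves in $\Sigma$, meaning closed 1-submanifolds with no component bounding a disc. Parallel and peripheral components are allowed. The functions $\phi\mapsto\prod_{\delta'}\operatorname{tr}\phi(\delta')$, with the product over the components of $\delta$, are linearly independent on $\operatorname{Hom}(\pi_1\Sigma,\mathrm{SL}_2)$.

**(F2)** The variety $\operatorname{Hom}(\pi_1\Sigma,\mathrm{SL}_2)$ is irreducible of dimension $3|\chi|+3$, and it is smooth at irreducible representations. This is immediate if $n>0$. For $n=0$ see [RBC, Go].

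**(F3)** (Bézout's inequality [Fu, §8.3]) The sum of the degrees of the irreducible components of the common zero set of polynomials of positive degrees $d_1,\dots,d_s$ is at most $d_1\cdots d_s$.

**(F4)** (Chardin [Ch], applied to the projective closure) Let $V$ be an irreducible complex affine variety of dimension $d$. The restrictions to $V$ of polynomials of degree at most $D$ span a space of dimension at most $\deg V\cdot\binom{D+d}{d}$.

Let $K$ be a finite cell decomposition of $\Sigma$ whose faces are attached along edge paths. Its *size* $|K|$ is the number of vertices, plus the number of edges, plus the total length of the face boundaries.

A *system of tubes* is a family of disjoint closed annuli $A_1,\dots,A_r$ in the interior of $\Sigma$, with $r\ge0$, such that:

- their cores are distinct curves;
- each $A_j$ is a subcomplex consisting of its two boundary circles, one further edge $e_j$, and one face.

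That face has boundary word $u_je_j(u_j')^{-1}e_j^{-1}$, where $u_j,u_j'$ are the edge loops around the two boundary circles. Edges other than the $e_j$ are *ordinary*. A *$j$-block* is an edge path $(u_j^{\,y}e_j)^{\pm1}$ with $y\in\mathbb Z$, and its *winding* is $|y|$.

**Proposition 4.** *Let $B\ge|K|$ and $m\ge1$ be integers, and let $p_j\ge1$ and $w_j\ge m$ be real numbers. Let $\mathcal F$ be a set of curves, each freely homotopic to a closed edge path with these properties:*

- *it is a concatenation of at most $Bm$ pieces, each an ordinary edge or a block;*
- *for each $j$, it has at most $p_j$ $j$-blocks, of total winding at most $w_j$.*

*Then*
$$|\mathcal F|\le C^B\,m^{2\xi}\prod_{j=1}^r\frac{p_jw_j}{m^2}.$$

*Proof.* **Step 1: flat connections.** Let $K$ have $\nu$ vertices and $E$ edges, and orient the edges. Let $R\subset\mathbb C^{4E}$ be the set of assignments $z$ of a matrix $z(e)\in\mathrm{SL}_2$ to each edge such that the product around each face is the identity. A reversed edge contributes the inverse matrix, whose entries are linear in those of $z(e)$.

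A spanning tree identifies $R$ with $\operatorname{Hom}(\pi_1\Sigma,\mathrm{SL}_2)\times\mathrm{SL}_2^{\nu-1}$. So $R$ is irreducible of dimension $3|\chi|+3\nu$. The group $H=\mathrm{SL}_2^{\nu}$ acts on $R$ by $z(e)\mapsto h_a z(e)h_b^{-1}$, where $e$ runs from $a$ to $b$. Traces of closed paths are $H$-invariant.

Let $z_0\in R$ correspond to a lift to $\mathrm{SL}_2$ of the holonomy of a complete hyperbolic structure on $S$. By (F2) it is a smooth point. Each $z_0(u_j)$ is hyperbolic.

**Step 2: twisting.** Let $Z$ be the algebraic set of tuples $v=(z,(\Pi_j),(\lambda_j))$, where $z\in R$, the $\Pi_j$ are $2\times2$ matrices, the $\lambda_j$ are scalars, and
$$\operatorname{tr}\Pi_j=1,\qquad\det\Pi_j=0,\qquad\lambda_jz(u_j)=\lambda_j^2\Pi_j+(\mathrm{Id}-\Pi_j).$$
These equations make $\Pi_j$ a projection of rank one and force $\lambda_j\ne0$. The formula
$$D_j(t)=t\,\Pi_j+t^{-1}(\mathrm{Id}-\Pi_j)$$
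defines a homomorphism $\mathbb C^*\to\mathrm{SL}_2$, and $z(u_j)=D_j(\lambda_j)$.

Choose $v_0\in Z$ over $z_0$. Since each $z_0(u_j)$ has distinct eigenvalues, the projection $Z\to R$ is a local biholomorphism at $v_0$.

For $\mu\in(\mathbb C^*)^r$ and $v\in Z$, define $\mu*v$ by replacing each $z(e_j)$ in $z$ with $D_j(\mu_j)z(e_j)$. The edge $e_j$ occurs only in the face of $A_j$, and $D_j(\mu_j)$ commutes with $z(u_j)$. Hence $\mu*v\in R$. Put
$$\Psi:H\times(\mathbb C^*)^r\times Z\to R,\qquad\Psi(h,\mu,v)=h\cdot(\mu*v).$$

We claim that the derivative of $\Psi$ in the variables $(h,\mu)$ is injective at $(1,1,v_0)$. Let $((\eta_a),(\tau_j))\in\mathfrak{sl}_2^\nu\oplus\mathbb C^r$ lie in its kernel. For each ordinary edge $e$ from $a$ to $b$ we have $\eta_az_0(e)=z_0(e)\eta_b$. So $\eta_a$ commutes with the holonomy group of the component of $\Sigma\setminus\bigcup_j\operatorname{int}A_j$ containing $a$.

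That component is $\pi_1$-injective and has negative Euler characteristic. Its holonomy is therefore non-elementary, and only scalar matrices commute with it. Thus every $\eta_a=0$. The equation on $e_j$ now reads $\tau_j(2\Pi_j-\mathrm{Id})z_0(e_j)=0$, so $\tau_j=0$. This proves the claim.

**Step 3: a slice of small degree.** Choose a complement $T\subset T_{z_0}R$ to the image of this derivative. Its dimension is
$$d=3|\chi|-r=2\xi+n-r.$$
Choose an affine subspace $\Lambda\subset\mathbb C^{4E}$ through $z_0$, transverse to $R$ there, with $T_{z_0}\Lambda\cap T_{z_0}R=T$. Near $v_0$, the algebraic set $\{v\in Z:z\in\Lambda\}$ is a complex manifold of dimension $d$. Let $V$ be its irreducible component through $v_0$. By the inverse function theorem,
$$\Psi\big(H\times(\mathbb C^*)^r\times V\big)\ \text{ contains a neighbourhood of $z_0$ in $R$.}\tag{2}$$

Apart from linear equations, we have used the following:

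- one quadric for each edge and for each tube;
- four equations of degree at most $f$ for each face of length $f$;
- four more equations for each tube, of degree at most the length of its face.

Since $f\le2^f$, (F3) gives $\deg V\le C^B$. Also $d\le3|\chi|\le3B$. By (F4), the space $\mathcal P$ of restrictions to $V$ of polynomials of degree at most $4Bm$ satisfies
$$\dim\mathcal P\le C^B\binom{4Bm+d}{d}\le C^B\frac{(7Bm)^d}{d!}\le C^B\exp(7B)\,m^d.\tag{3}$$

**Step 4: the count.** Let $c_1,\dots,c_n$ be the boundary loops of $\Sigma$. For $\gamma\in\mathcal F$ and $b\in\{0,\dots,m-1\}^n$, put
$$f_{\gamma,b}(z)=\operatorname{tr}z(\gamma)\prod_{l=1}^n\big(\operatorname{tr}z(c_l)\big)^{b_l}.$$
These are the trace functions of $|\mathcal F|m^n$ distinct multicurves, so by (F1) they are linearly independent on $R$.

The functions $F_{\gamma,b}(\mu,v)=f_{\gamma,b}(\mu*v)$ are then linearly independent on $(\mathbb C^*)^r\times V$. Indeed, by $H$-invariance and (2), a linear relation among them gives the same relation among the $f_{\gamma,b}$ near $z_0$. By irreducibility it then holds on all of $R$.

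The holonomy of $\mu*v$ along $u_j^{\,y}e_j$ is $D_j(\lambda_j^y\mu_j)z(e_j)$. Expanding the trace along the given edge path, we can therefore write $F_{\gamma,b}$ as a sum of terms
$$\Big(\prod_j\mu_j^{x_j}\lambda_j^{y_j}\Big)\,Q(z,\Pi),\qquad x_j,y_j\in\mathbb Z,\quad|x_j|\le p_j,\quad|y_j|\le w_j,$$
where $Q$ is a polynomial. Each piece of the path contributes at most $2$ to $\deg Q$. The boundary loops consist of at most $B$ ordinary edges in all. So $\deg Q\le3Bm$.

Write $y_j=mt_j+y_j'$ with $0\le y_j'<m$, and absorb $\prod_j\lambda_j^{y_j'}$ into $Q$. Since $r\le B$, the resulting polynomial has degree at most $4Bm$. Hence every $F_{\gamma,b}$ lies in
$$\sum_{x,t}\Big(\prod_j\mu_j^{x_j}\lambda_j^{mt_j}\Big)\mathcal P.$$
Here $x_j$ takes at most $2p_j+1\le3p_j$ values, and $t_j$ takes at most $2w_j/m+2\le4w_j/m$ values. By (3),
$$|\mathcal F|\,m^n\le C^Bm^{2\xi+n-r}\prod_{j=1}^r\frac{12\,p_jw_j}{m}.$$
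Dividing by $m^n$ proves the proposition. ∎

## 3. A count that is uniform over moduli space

Let $X$ be a complete hyperbolic structure of finite area on $S$. We use the standard thick–thin decomposition [Bu, Chapter 4].

Let $\alpha_1,\dots,\alpha_r$ be the simple closed geodesics of length less than $1/10$. They are disjoint, so $r\le\xi$. Let $A_j$ be the collar of $\alpha_j$ bounded by the two equidistant circles of length $1$. At each cusp take the region bounded by the horocycle of length $1$. All these regions are disjoint. They lie well inside the disjoint standard collars and cusp regions, whose boundary circles have length at least $2$. Let $Y$ be the complement of their interiors.

Give $A_j$ its rotationally symmetric conformal coordinates
$$(\theta,t)\in(\mathbb R/\mathbb Z)\times[0,q_j^2].$$
If $\alpha_j$ has length $\ell_j$, the modulus is $q_j^2=(2/\ell_j)\arccos\ell_j$, so $q_j\ge1$.

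The possibly disconnected surface $Y$ has uniformly bounded geometry. The injectivity radius of $X$ on $Y$ is at least $c$. The boundary circles have length $1$, geodesic curvature at most $1$ in absolute value, and disjoint collars of width $c$. Moreover, $Y$ has area at most $2\pi|\chi|$.

Consequently $Y$ has a triangulation with at most $C\xi$ triangles for which $Y$ is $C$-bi-Lipschitz to the corresponding complex of unit equilateral triangles. The standard construction is as follows. Put equally spaced points on the boundary circles, at a small universal spacing $\varepsilon$. Extend them to a maximal $0.9\varepsilon$-separated set in a fixed neighbourhood of $Y$, take the Delaunay triangles, and bend the boundary chords onto $\partial Y$. We may assume that the two points of $\partial A_j$ with $\theta=0$ are vertices. Simplicial approximation gives:

**(T)** A path in $Y$ of length $\ell$ between vertices is homotopic, relative to its endpoints, to an edge path with at most $C(\ell+1)$ edges. The same holds for closed loops up to free homotopy.

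Add the edge $e_j=\{\theta=0\}$ and one face in each $A_j$. This gives a cell decomposition $K$ of $Y\cup\bigcup_jA_j\cong\Sigma$ with $|K|\le C\xi$. Every subfamily of the $A_j$ is a system of tubes.

Let $\sigma$ be the length element equal to $|d\theta+i\,dt|/q_j$ on $A_j$ and to zero outside these collars. It gives each $A_j$ area $1$. Define the conformal length element
$$\rho_X=ds_{\mathrm{hyp}}+\sigma.$$
Then
$$\operatorname{Area}(\rho_X)\le2(2\pi|\chi|+r)\le28\,\xi.\tag{4}$$
Call a curve *$L$-short on $X$* if it has a smooth embedded representative, transverse to $\partial Y$, of $\rho_X$-length at most $L$.

**Proposition 5.** *For every $X$ and every $L\ge0$, at most $C^\xi(1+L/\xi)^{2\xi}$ curves are $L$-short on $X$.*

*Proof.* Discard the at most $\xi$ curves $\alpha_j$. Let $\gamma$ be a representative, as in the definition, of any other $L$-short curve. The part of $\gamma$ outside $Y$ consists of finitely many arcs. Each either *returns* to the boundary circle from which it started, or *crosses* some $A_j$.

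Consider a returning arc of hyperbolic length $\ell$. Being embedded, it cuts a disc off its collar or cusp region. So it is homotopic, relative to its endpoints, to a boundary arc of length at most $1$. If $\ell\le1$, it stays within distance $1$ of its boundary circle, where the projection to that circle is $3$-Lipschitz. In either case we may replace it by a path in $\partial Y$ of length at most $3\ell$.

Now consider an arc crossing $A_j$, of $\sigma$-length $s$. Its $t$-coordinate changes by $q_j^2$, so $s\ge q_j$. The total variation of $\theta$ along it is at most $q_js$. Slide each endpoint along $\partial A_j$ to $\theta=0$, a distance of at most $1/2$. The arc is then homotopic to a $j$-block of winding at most $q_js+1\le2q_js$.

Let $s_j$ be the total $\sigma$-length of the arcs crossing $A_j$. Then $\sum_js_j\le L$, and
$$\#\{j\text{-blocks}\}\le s_j/q_j,\qquad\text{total winding of the $j$-blocks}\le2q_js_j.\tag{5}$$
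In particular there are at most $L$ blocks. The rest of the modified loop consists of at most $L+1$ paths in $Y$, of total length at most $4L$. By (T), $\gamma$ is homotopic to a concatenation of these blocks and at most $C(L+1)$ edges of $Y$.

Put $m=\lfloor L/\xi\rfloor+1$, so that $L<\xi m$. There is an integer $B$ with $|K|\le B\le C\xi$ such that all these concatenations have at most $Bm$ pieces.

Assign to $\gamma$ the vector $a=(a_j)$ with $a_j=\lceil s_j/m\rceil\ge0$. Since $\sum_ja_j\le L/m+r\le2\xi$, there are at most $\binom{2\xi+r}{r}\le8^\xi$ possible vectors.

Fix $a$, and let $J=\{j:a_j>0\}$. Curves with this vector have no $j$-blocks for $j\notin J$. Apply Proposition 4 to them, using the tubes $A_j$ for $j\in J$, with
$$p_j=a_jm/q_j,\qquad w_j=2q_ja_jm.$$
By (5), these bound the number of $j$-blocks and their winding. Clearly $w_j\ge m$. If the vector $a$ occurs at all, then $q_j\le s_j\le a_jm$ for $j\in J$, so $p_j\ge1$.

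The moduli cancel, since $p_jw_j/m^2=2a_j^2$. So the number of curves with vector $a$ is at most
$$C^\xi m^{2\xi}\prod_{j\in J}2a_j^2\ \le\ C^\xi m^{2\xi}\,2^\xi\,4^{\sum_ja_j}\ \le\ (32C)^\xi m^{2\xi}.$$
Summing over $a$ finishes the proof. ∎

## 4. Few crossings make many curves short

**Lemma 6.** *Let $\Gamma$ be a set of $N\ge1$ curves, and let $I=\operatorname{cr}(\Gamma)$. There is a hyperbolic structure $X$ on which at least $N/2$ members of $\Gamma$ are $L$-short, where*
$$L=\frac{30\sqrt{\xi(I+N)}}{N}.$$

*Proof.* Realize $\Gamma$ in pairwise minimal position without triple points. Let $n_\gamma$ be the number of crossings on $\gamma$, so that $\sum_\gamma n_\gamma=2I$.

For each $\gamma$ take a flat annulus $U_\gamma$ of width $1$ and circumference $2n_\gamma+1$. Plumb these annuli along disjoint unit squares, one for each crossing, to form a regular neighbourhood of the union of the curves. Extend this flat metric to a smooth Riemannian metric on the closed surface obtained by filling in the punctures. Write $ds$ and $dA$ for its length and area elements. Every point lies in at most two of the $U_\gamma$, and their areas sum to $4I+N$.

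Remove the punctures again, and let $X$ be the complete hyperbolic metric in the resulting conformal class. It has finite area. Write $\rho_X=\varphi\,ds$. By Cauchy–Schwarz and (4),
$$\sum_\gamma\int_{U_\gamma}\varphi\,dA\le(4I+N)^{1/2}\Big(\sum_\gamma\int_{U_\gamma}\varphi^2\,dA\Big)^{1/2}\le\sqrt{56\,\xi\,(4I+N)}\le\frac{NL}2.$$
Thus $\int_{U_\gamma}\varphi\,dA\le L$ for at least half of the $\gamma$.

Since $U_\gamma$ has width $1$, this integral is the mean $\rho_X$-length of the circles parallel to its core. These circles are smooth embedded representatives of $\gamma$. A set of them of positive measure has length at most the mean, and by Sard's theorem almost all of them are transverse to $\partial Y$. So $\gamma$ is $L$-short. ∎

In Lemma 6 we have $(L/\xi)^2\le900\big(1+I/(\xi N^2)\big)$. Combining the lemma with Proposition 5 gives the main inequality.

**Corollary 7.** *Every set $\Gamma$ of $N\ge1$ curves on $S$ satisfies*
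$$N^{1/\xi}\le C\Big(1+\frac{\operatorname{cr}(\Gamma)}{\xi N^2}\Big).\tag{6}$$

## 5. Proofs of the theorems

**Lemma 8.** *For every integer $h\ge0$, there is a $4\xi h$-system on $S$ of size $(h+1)^\xi$.*

*Proof.* Fix a pants decomposition $\beta_1,\dots,\beta_\xi$, with disjoint annular neighbourhoods of the $\beta_j$. Consider the multicurves without peripheral components whose Dehn–Thurston intersection coordinates are all equal to $2$. Choose one, $\delta$, with as few components as possible.

The two strands of $\delta$ in the annulus around $\beta_j$ lie on the same component. Otherwise, changing the $j$-th twist coordinate by one would reconnect their four endpoints and merge two components. In each pair of pants, any two non-peripheral cuffs are joined by an arc of $\delta$. Since $S$ is connected and every component of $\delta$ crosses some $\beta_j$, it follows that $\delta$ is a single curve.

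Let $T_j$ be the Dehn twist about $\beta_j$. The curves
$$\delta_t=T_1^{t_1}\cdots T_\xi^{t_\xi}(\delta),\qquad t\in\{0,\dots,h\}^\xi,$$
have distinct Dehn–Thurston coordinates, so they are distinct. Draw $\delta_s$ and $\delta_t$ by twisting two disjoint parallel copies of $\delta$. They meet only in the annuli. In the $j$-th annulus, each of the four pairs of strands crosses $|s_j-t_j|$ times. Hence
$$i(\delta_s,\delta_t)\le4\sum_j|s_j-t_j|\le4\xi h.\qquad∎$$

### Proof of Theorem 1

The lower bound is Lemma 8 with $h=\lfloor k/(4\xi)\rfloor$. A $k$-system of size $N$ has crossing number at most $kN^2/2$, so (6) gives the upper bound. ∎

### Proof of Theorem 2

*Lower bounds.* Hubard and Parlier [HP, Theorem 1.2] proved that, for $N\ge e^6(|\chi|+1)$,
$$\operatorname{cr}_S(N)\ge\frac{N^2}{128|\chi|}\log^2\frac{N}{e^6(|\chi|+1)}.$$
We also have $\operatorname{cr}_S(N)\ge N-\xi$, because deleting one curve for each crossing leaves a disjoint family. Use the first inequality when $N\ge9e^{12}\xi$ and the second otherwise. This gives
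$$\operatorname{cr}_S(N)\ge c\,\frac{N^2}{\xi}\log^2\frac N\xi\qquad(N\ge2\xi),$$
which is the lower bound in the first range.

If $N\ge2^\xi$, then $\log(N/\xi)\ge c\xi$, so $\operatorname{cr}_S(N)\ge c\,\xi N^2$. The term $1$ in (6) can therefore be absorbed into the other term. We obtain $\operatorname{cr}_S(N)\ge c\,\xi N^{2+1/\xi}$.

*Upper bounds.* Lemma 8 with $h=\lceil N^{1/\xi}\rceil-1$ gives, for all $N$,
$$\operatorname{cr}_S(N)\le2\xi N^{2+1/\xi}.\tag{7}$$

Now let $2\xi\le N\le2^\xi$. Choose a positive integer $h\asymp\log(N/\xi)$ with $2^h/(h+1)\ge3N/\xi$. If $h+1>|\chi|$, then $\log(N/\xi)\ge c\xi$, and (7) suffices.

Otherwise, cut $S$ along $g$ curves to get a sphere with $|\chi|+2$ holes, and decompose this sphere into a chain of $|\chi|$ pairs of pants. Grouping consecutive pants gives
$$p=\Big\lfloor\frac{|\chi|}{h+1}\Big\rfloor\ge\frac{\xi}{3(h+1)}$$
essential subsurfaces with disjoint interiors. Each is a sphere with $h+3$ holes and so has complexity $h$.

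By Lemma 8, each subsurface carries a $4h$-system of $2^h$ curves. All these curves are distinct in $S$, and $p2^h\ge N$. Choose $N$ of them, at most $\lceil N/p\rceil$ from each subsurface. Each chosen curve meets fewer than $N/p$ others. The crossing number is thus at most
$$\frac{2hN^2}{p}\le\frac{6h(h+1)N^2}{\xi}\le C\,\frac{N^2}{\xi}\log^2\frac N\xi.\qquad∎$$

### Proof of Theorem 3

Deleting an edge that separates two distinct regions, not both punctured, preserves the hypothesis and does not increase any crossing count. So we may assume that there is just one region if $n=0$, and that every region is punctured if $n>0$.

Repeatedly delete vertices of valence one together with their edges, and suppress vertices of valence two. The resulting connected graph has Euler characteristic $\chi$ or $\chi-1$, and all its valences are at least three. It therefore has at most $3(|\chi|+1)$ edges.

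Let $K$ be the dual cell decomposition of $\Sigma$. It has one vertex in each region, one edge across each edge of $G$, and one face around each vertex of $G$. In a punctured region, we put the vertex on the corresponding circle of $\partial\Sigma$ and make that circle a loop edge. Then $|K|\le C\xi$.

A loop crossing $G$ at most $L$ times is cut by $G$ into at most $L$ arcs. Slide their endpoints along the edges of $G$ to the dual edges. An arc in a disc region becomes homotopic to two half-edges of $K$. An embedded arc in a punctured region is homotopic to a path along the boundary of the region that passes each corner at most once. It therefore becomes homotopic to two half-edges with at most one traversal of the loop edge between them.

So every curve being counted is represented by a path of at most $2L$ edges of $K$. Proposition 4 with $r=0$, $m=\lfloor L/\xi\rfloor+1$ and $B=\max(|K|,2\xi)$ gives the bound.

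For a filling pair, let $G$ be the union of the geodesic representatives of $\alpha$ and $\beta$ in a hyperbolic metric. A small perturbation of the geodesic representative of $\gamma$ crosses $G$ exactly $i(\gamma,\alpha)+i(\gamma,\beta)$ times. Take $L=2k$. ∎

Finally, we improve the quasi-polynomial bound of [Ao] for square-tiled surfaces.

**Corollary 9.** *On any closed surface of genus $g\ge2$ tiled by unit squares, at most $C^g(1+L/g)^{6g-6}$ curves have a representative of length at most $L$.*

*Proof.* Such a representative is homotopic to a path along at most $C(L+1)$ sides of squares. Apply Theorem 3 to the graph dual to the tiling. ∎
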